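\documentclass[11pt, letterpaper]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
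\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\newtheorem{assume}[thm]{Standing assumptions}

\numberwithin{equation}{section}

\begin{document}

\title{Length spectra and commensurability of polygonal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Reid asked whether isospectral hyperbolic surfaces are commensurable. We prove
this when one of the surfaces is commensurable with a compact reflection
polygon, provided that some trace is not an algebraic integer or that some
Galois conjugation lengthens a closed geodesic. For these surfaces the set of
lengths, without multiplicities, determines the commensurability class, and every
isospectral pair comes from Sunada's construction.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

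\section{Introduction}
\label{sec:intro}

\subsection{Main result}\label{sec:mainthm}
Let $G=\PGL(2,\bbR)$ be the isometry group of the hyperbolic plane. By a
\emph{surface group} we mean a torsion-free cocompact lattice
$\Gamma\subseteq\PSL(2,\bbR)$, and by a \emph{surface} we mean the quotient
$X=\Gamma\bs\bbH^2$. Write $\ell(g)$ for the translation length of $g$, and
$\calL(X):=\{\ell(g): 1\neq g\in\Gamma\}$ for the \emph{length set} of $X$. Two
surfaces are \emph{isospectral} if their primitive closed geodesics have the same
lengths with the same multiplicities. By Huber's theorem, this is equivalent to
having the same Laplace spectrum (see \cite{buser}). Isospectral surfaces need
not be isometric \cite{vigneras,sunada}. In the arithmetic case, however, they
always have a common finite cover:

\begin{thm}[{Reid \cite{reid-duke}}]
Isospectral arithmetic surfaces are commensurable.
\end{thm}

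The proof recovers the invariant trace field and quaternion algebra from the
spectrum. These invariants do not classify non-arithmetic surfaces up to
commensurability, and the general case is a well-known problem
(see \cite{reid-survey,futer-millichap,wu}).

\begin{question}[Reid]\label{q:reid}
Are isospectral hyperbolic surfaces commensurable?
\end{question}

Chinburg--Hamilton--Long--Reid \cite{chlr} and Prasad--Rapinchuk
\cite{prasad-rapinchuk} have treated arithmetic manifolds of higher dimension.
Wolpert proved that outside a proper analytic subset of Teichm\"uller space, a
surface is determined by its spectrum \cite{wolpert} (see also \cite{blqs}). This
gives no information about the surfaces that do have isospectral partners. In the
other direction, Futer--Millichap showed that incommensurable surfaces, and
incommensurable 3-manifolds, can share an arbitrarily long initial part of the
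length spectrum \cite{futer-millichap}. We know of no published result that
answers Question \ref{q:reid} for a whole non-arithmetic commensurability class
of closed surfaces.

Our theorem uses the following terms.

\begin{dfn}\label{dfn:main}\mbox{}
\begin{enumerate}[(1)]
\item $X$ is \emph{polygonal} if $\Gamma$ is commensurable with the group
generated by the reflections in the sides of a compact polygon whose angles are
submultiples of $\pi$.
\item $X$ is \emph{dominant} if for every $\ell\in\calL(X)$, the number $e^\ell$
is an algebraic unit whose Galois conjugates all have modulus in
$[e^{-\ell},e^\ell]$.
\item $X$ and $Y$ form a \emph{Sunada pair} if they are isometric to
$\Phi_1\bs Z$ and $\Phi_2\bs Z$, where $\Phi$ is a finite group of isometries of
a surface $Z$, and the subgroups $\Phi_1,\Phi_2$ meet each conjugacy class of
$\Phi$ in the same number of elements.
\end{enumerate}
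\end{dfn}

All traces of a dominant surface are algebraic integers. In particular there are
only countably many dominant surfaces. The arithmetic surfaces are among them.

\begin{thm}\label{thm:main}
Let $X$ be a polygonal surface that is not dominant, and let $Y$ be any surface.
\begin{enumerate}[(1)]
\item If $\calL(X)=\calL(Y)$, then $X$ and $Y$ are commensurable.
\item If $X$ and $Y$ are isospectral, then they form a Sunada pair.
\end{enumerate}
\end{thm}

Nothing is assumed about $Y$. The hypothesis of (1) is much weaker than
isospectrality: by work of Leininger--McReynolds--Neumann--Reid \cite{lmnr}, every
commensurability class contains pairs with equal length sets and arbitrarily
large ratio of areas. Further, $X$ need not be generic in any sense. It may be
defined over a number field, and the hypothesis can be checked on a single closed
geodesic.

\begin{ex}
Take a right-angled hexagon whose alternate sides have lengths $a,b,c$, where
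$\cosh a$, $\cosh b$ and $\cosh c$ are rational and $2\cosh a\notin\bbZ$. Its
reflection group has algebraic traces and contains a translation of length $2a$.
Since $e^{2a}+e^{-2a}=(2\cosh a)^2-2$ is not an algebraic integer, no power of
$e^{2a}$ is a unit. So Theorem \ref{thm:main} applies to the genus two surface
assembled from four copies of the hexagon, and to every surface commensurable
with it.
\end{ex}

We do not settle Question \ref{q:reid} in general. Theorem \ref{thm:main} omits
countably many polygonal surfaces. It follows from a criterion that makes sense
for every surface (Theorem \ref{thm:gap}), but for non-polygonal surfaces we
verify the criterion only under a further hypothesis (Theorem \ref{thm:stretch}).

\subsection{Outline of proofs}\label{sec:outline}
Equality of two lengths usually says nothing about the corresponding words in
$\Gamma$ and in $\Gamma'=\pi_1(Y)$. We look for geodesics for which it does. Apply
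a field embedding $\sigma$ to the matrix entries. The new translation length
$\ell_\sigma$ is a function of the old one, so the maximal stretch
$\beta=\sup\ell_\sigma/\ell$ and the deficit $D=\beta\ell-\ell_\sigma$ can be read
off from the length set.

For a suitable $\sigma$, long geodesics of small deficit cannot cross at a
definite angle. On a polygonal surface we compare such a geodesic with its mirror
images, and find that only finitely many primitive geodesics have small deficit
(Subsection \ref{sec:mirrors}). A geodesic of bounded deficit then spends all but
a bounded amount of time winding around these (Subsections \ref{sec:norms} and
\ref{sec:blocks}).

Equality of lengths thus becomes an exponential Diophantine equation with a
bounded number of terms. We show that it forces the two words to agree letter by
letter, up to conjugation (Subsection \ref{sec:matching}). The algebraic lemma
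needed for this is proved in Section \ref{sec:trace}. One well-chosen word then
produces a finite orbit of $\Gamma$ in $\Gamma'\bs G$, which gives commensurability
(Subsection \ref{sec:end}).

In Section \ref{sec:sunada} we count these geodesics with multiplicity and prove
part (2). Section \ref{sec:stretch} concerns surfaces that are not polygonal.

\subsection{Motivations and connections}\label{sec:connect}

\subsubsection{The converse of Sunada's theorem}
Sunada pairs are isospectral \cite{sunada}. Pesce proved a converse for covers of
a fixed manifold with a generic Riemannian metric \cite{pesce}. In Theorem
\ref{thm:main}(2) the metric is given, and the common quotient is part of the
conclusion. A normal subgroup of a finite group is a union of conjugacy classes,
so the proof in Section \ref{sec:sunada} also gives:

\begin{cor}
Let $X=\Gamma\bs\bbH^2$ be polygonal and not dominant. If $\Gamma$ is normal in its
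commensurator in $G$, then every surface isospectral to $X$ is isometric to $X$.
\end{cor}

\subsubsection{Stretch laminations and joint spectral radius}
The constant $\beta$ was studied by Thurston for pairs of Fuchsian representations
\cite{thurston}, and by Gu\'eritaud--Kassel for more general pairs \cite{gk}. They
show that the maximally stretched geodesics form a lamination when $\beta>1$.
Lemma \ref{lem:cross} is a version of this fact, proved by a trace identity so
that it also covers $p$-adic fields. A related non-crossing property appears in
work of Bochi--Rams \cite{bochi-rams}. The norms of Subsection \ref{sec:norms} are
adapted from the extremal norms used in the theory of the joint spectral radius
\cite{rota-strang,barabanov,bochi-garibaldi}.

\section{Proofs}\label{sec:proofs}

\subsection{Conjugates and deficits}\label{sec:deficit}
We represent elements of surface groups by matrices in $\SL(2,\bbR)$, defined up to
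sign. Fix a basepoint $o\in\bbH^2$.

\begin{dfn}
A \emph{conjugate} of a surface group $\Gamma$ is a field embedding
$\sigma:F\to K$. Here $F\subseteq\bbR$ is a finitely generated field containing the
matrix entries of $\Gamma$, and $K$ is $\bbC$ or a finite extension of $\bbQ_p$, with
its standard absolute value.
\end{dfn}

We can always extend $\sigma$ to a larger finitely generated field, after replacing
$K$ by a finite extension. We do so without comment, for instance to treat two
surface groups at once.

Let $\ell_\sigma(g)$ be twice the logarithm of the spectral radius of $\sigma(g)$.
It depends only on $\tr g=\pm2\cosh(\ell(g)/2)$, and hence only on $\ell(g)$. Since
$\det\sigma(g)=1$, we have
\begin{equation}\label{eq:trace}
\Big|\,|\sigma(\tr g)|-e^{\ell_\sigma(g)/2}\Big|\leq 1.
\end{equation}
Define the \emph{maximal stretch} and the \emph{deficit} by
$$\beta:=\sup_{1\neq g\in\Gamma}\frac{\ell_\sigma(g)}{\ell(g)},\qquad
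D(g):=\beta\ell(g)-\ell_\sigma(g)\geq0.$$
The supremum is finite, because every $g$ is conjugate to an element of word
length $O(\ell(g))$. Note that $D(g^n)=|n|D(g)$.

\begin{dfn}\label{dfn:gap}
The conjugate $\sigma$ is \emph{expanding} if $K=\bbC$ and $\beta>1$, or if $K$ is
$p$-adic and $\beta>0$. It has a \emph{gap} for $\Gamma$ if $\beta>0$ and, for some
$\eta>0$, only finitely many conjugacy classes of primitive elements satisfy
$D<\eta$.
\end{dfn}

We call $g\neq1$ \emph{extremal} if $D(g)=0$, and we call its axis an
\emph{extremal axis}. If there is a gap, then the extremal axes lie in finitely many
$\Gamma$-orbits. In that case we always take $\eta$ so small that $D(g)<\eta$ implies
$D(g)=0$.

\begin{lemma}\label{lem:expanding}
If $X$ is not dominant, then $\Gamma$ has an expanding conjugate.
\end{lemma}

\begin{proof}
Let $\mu=e^{\ell(g)}$ violate Definition \ref{dfn:main}(2), and take $F$ to contain
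$\sqrt{\mu}$. Then $\ell_\sigma(g)=\big|\log|\sigma(\mu)|\big|$. If $\mu$ is
transcendental, or has a Galois conjugate with modulus outside $[\mu^{-1},\mu]$,
there is $\sigma:F\to\bbC$ with $\ell_\sigma(g)>\ell(g)$. Otherwise $\mu$ is algebraic
and not a unit, so there is a $p$-adic $\sigma$ with $|\sigma(\mu)|\neq1$.
\end{proof}

\subsection{Crossings and mirrors}\label{sec:mirrors}

\begin{lemma}\label{lem:cross}
Let $\sigma$ be expanding. Let $g_k,h_k\in\Gamma$ have lengths tending to infinity
and deficits tending to zero. If their axes cross at angles converging to $\phi$,
then $\phi\in\{0,\pi\}$.
\end{lemma}

\begin{proof}
Suppose not, so that $p_\pm:=(1\pm\cos\phi)/2$ both lie in $(0,1)$. Choose lifts
with positive trace. Write $a=\ell(g_k)/2$ and $b=\ell(h_k)/2$, and let $\phi_k$ be the
angle between the oriented axes. Then
$$\tr(g_kh_k^{\pm1})=2\cosh a\cosh b\pm2\sinh a\sinh b\cos\phi_k
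=(p_\pm+o(1))e^{a+b}.$$
By \eqref{eq:trace} and the inequality $\ell_\sigma\leq\beta\ell$, we get
$$|\sigma(\tr g_kh_k^{\pm1})|\leq(p_\pm^\beta+o(1))e^{\beta(a+b)}.$$
Since the deficits tend to zero,
$|\sigma(\tr g_k\tr h_k)|=(1+o(1))e^{\beta(a+b)}$. Now apply $\sigma$ to the identity
$\tr g\tr h=\tr gh+\tr gh^{-1}$. For $K=\bbC$ we obtain $1\leq p_+^\beta+p_-^\beta$,
which is false since $\beta>1$ and $p_++p_-=1$. For $p$-adic $K$ we obtain
$1\leq\max(p_+^\beta,p_-^\beta)$, which is false since $\beta>0$.
\end{proof}

We will produce gaps by the following observation.

\begin{lemma}\label{lem:criterion}
Let $\beta>0$, and let $\calE$ be a finite set of closed geodesics of $X$. Suppose
that whenever $\ell(g_k)\to\infty$, $D(g_k)\to0$ and the axes of $g_k\in\Gamma$
converge to a geodesic $c$, the geodesic $c$ covers a member of $\calE$. Then
$\sigma$ has a gap.
\end{lemma}

\begin{proof}
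Otherwise there are pairwise non-conjugate primitive elements $g_k$ with
$D(g_k)\to0$, and their lengths tend to infinity. By hypothesis, the corresponding
periodic orbits in the compact space $T^1X$ accumulate only on the finitely many
periodic orbits lying over $\calE$. A finite union of periodic orbits of the
geodesic flow has a neighborhood that contains no other complete orbit. This is a
contradiction.
\end{proof}

\begin{prop}\label{prop:polygon}
If $X$ is polygonal, then every expanding conjugate has a gap.
\end{prop}

\begin{proof}
Let $W$ be the reflection group, and let $\Gamma_0\subseteq\Gamma\cap W$ be a normal
subgroup of finite index in $W$. Choose $n\geq1$ such that $g^n\in\Gamma_0$ for all
$g\in\Gamma$. Let $g_k$ and $c$ be as in Lemma \ref{lem:criterion}.

Suppose that $c$ meets the mirror of a reflection $s\in W$ transversally, but not at
a right angle. Then $c$ and $sc$ are distinct and cross. They are the limits of the
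axes of $g_k^n$ and $sg_k^ns$. These two elements lie in $\Gamma_0$ and have the same
length, so both have deficit $nD(g_k)\to0$. This contradicts Lemma \ref{lem:cross}.
Hence $c$ is perpendicular to every mirror that it meets transversally.

Let $R$ exceed the diameter of the polygon. A segment that meets no mirror
transversally lies in one closed tile, so it has length less than $R$. It follows
that $c$ is the common perpendicular of two distinct mirrors at distance at most
$3R$. Such pairs of mirrors lie in finitely many $W$-orbits, and hence in finitely
many $\Gamma_0$-orbits. The common perpendicular of each pair is the axis of the
product of the two reflections, so it covers a closed geodesic of $X$. Now Lemma
\ref{lem:criterion} applies.
\end{proof}

This is the only place where polygons are used. Next we pass the gap to the second
surface.

\begin{lemma}\label{lem:transfer}
Let $Y=\Gamma'\bs\bbH^2$ satisfy $\calL(Y)=\calL(X)$, and let $\sigma$ have a gap for
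$\Gamma$. Assume that $\sigma$ is expanding or that $X$ and $Y$ are isospectral. Then
$\sigma$ has a gap for $\Gamma'$, with the same maximal stretch $\beta$.
\end{lemma}

\begin{proof}
Since $\ell_\sigma$ is a function of $\ell$, the two groups have the same $\beta$, and
$D$ is the same function of $\ell$ on both. This settles the isospectral case. In
general it shows that no element of $\Gamma'$ has $0<D<\eta$. If $\sigma$ is expanding,
then Lemma \ref{lem:cross}, applied to powers of extremal elements, shows that no
two extremal axes of $\Gamma'$ cross. They therefore cover disjoint simple closed
geodesics of $Y$, of which there can only be finitely many.
\end{proof}

\subsection{Extremal norms}\label{sec:norms}
In this subsection we only assume $\beta>0$. Equip $K^2$ with the sup norm $|\cdot|$,
and matrices with the operator norm.

\begin{lemma}\label{lem:norms}
There is $C_0$ such that $\|\sigma(g)\|\leq C_0e^{\beta d(o,go)/2}$ for all
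$g\in\Gamma$. Further, there are norms $\|\cdot\|_x$ on $K^2$, for $x\in\bbH^2$, such
that
$$\|\sigma(g)w\|_{gx}=\|w\|_x\qquad\text{and}\qquad
\|w\|_x\leq e^{\beta d(x,y)/2}\|w\|_y.$$
\end{lemma}

\begin{proof}
As $\Gamma$ is absolutely irreducible, it contains a basis $s_1,\dots,s_4$ of
$M_2(F)$. Then the $\sigma(s_i)$ form a basis of $M_2(K)$, so $\|M\|$ is bounded by a
constant times $\max_i|\tr(M\sigma(s_i))|$. By \eqref{eq:trace},
$$|\sigma(\tr gs_i)|\leq1+e^{\beta\ell(gs_i)/2}\leq1+e^{\beta d(o,gs_io)/2},$$
which gives the first assertion. It implies that
$$\|w\|_x:=\sup_{h\in\Gamma}\,e^{-\beta d(x,ho)/2}\,|\sigma(h)^{-1}w|$$
is finite. Both properties of these norms follow directly from the formula.
\end{proof}

In particular $\|w\|_x$ is continuous in $(x,w)$. Fix a metric on the compact space
$$\calS:=\Gamma\bs\big(T^1\bbH^2\times\bbP^1(K)\big).$$
To a unit speed geodesic $c$ and a vector $w\neq0$ we attach the path
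$\xi(t):=[\dot c(t),w]$ in $\calS$ and the function
$$\delta(t):=\beta t-2\log\|w\|_{c(t)}.$$
By Lemma \ref{lem:norms}, $\delta$ is non-decreasing.

Suppose that $\ell_\sigma(g)>0$. The eigenvalues of $\sigma(g)$ have different absolute
values, so they lie in $K$. Take for $c$ the oriented axis of $g$, and for $w$ an
eigenvector for the smaller eigenvalue. Then
$\|w\|_{c(t+\ell(g))}=\|\sigma(g)^{-1}w\|_{c(t)}=e^{\ell_\sigma(g)/2}\|w\|_{c(t)}$, so
\begin{equation}\label{eq:delta}
\delta(t+\ell(g))-\delta(t)=D(g).
\end{equation}
Thus $\delta$ records where along the geodesic the deficit is incurred. Conversely,
a segment on which $\delta$ is almost constant can be closed up with small deficit:

\begin{lemma}\label{lem:closing}
For every $\eta>0$ there are $\eps,T>0$ with the following property. Let $c$ and $w$
be arbitrary, and suppose that
$$t'-t\geq T,\qquad d(\xi(t),\xi(t'))<\eps,\qquad\delta(t')-\delta(t)<\eps.$$
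Then some $1\neq h\in\Gamma$ has $D(h)<\eta$, and its axis passes within distance $1$
of both $c(t)$ and $c(t')$.
\end{lemma}

\begin{proof}
Take a sequence $(c_k,w_k)$ of counterexamples with $t=0$, $t'=T_k\to\infty$ and
$\eps\to0$. After translating by $\Gamma$, rescaling $w_k$ and passing to a
subsequence, we have $\dot c_k(0)\to v$ and $w_k\to w\neq0$. There are $h_k\in\Gamma$
and $\Lambda_k\in K^\times$ such that
$$h_k^{-1}\dot c_k(T_k)\to v\qquad\text{and}\qquad M_kw_k\to w,
\quad\text{where }M_k:=\Lambda_k^{-1}\sigma(h_k)^{-1}.$$
By the closing lemma for the geodesic flow, $\ell(h_k)=T_k+o(1)$, and the axis of
$h_k$ passes within $o(1)$ of $c_k(0)$ and $c_k(T_k)$. By equivariance,
$$\|w_k\|_{c_k(T_k)}=|\Lambda_k|\,\|M_kw_k\|_{h_k^{-1}c_k(T_k)}
=(1+o(1))\,|\Lambda_k|\,\|w_k\|_{c_k(0)}.$$
The assumption on $\delta$ therefore gives $2\log|\Lambda_k|=\beta T_k+o(1)$.

By Lemma \ref{lem:norms}, the matrices $M_k$ are bounded. Any limit $M$ satisfies
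$Mw=w$ and $\det M=\lim\Lambda_k^{-2}=0$, and so has trace $1$. Hence
$|\sigma(\tr h_k)|=(1+o(1))|\Lambda_k|$. By \eqref{eq:trace} we get
$\ell_\sigma(h_k)=\beta T_k+o(1)$, so $D(h_k)\to0$. This is a contradiction.
\end{proof}

\subsection{Geodesics of bounded deficit}\label{sec:blocks}

\begin{prop}\label{prop:blocks}
Suppose that $\sigma$ has a gap for $\Gamma$.
\begin{enumerate}[(1)]
\item $\Gamma$ contains an extremal element.
\item For every $B>0$ there are $s_0$ and a finite set $\calB\subseteq\Gamma$ with the
following property. Every $g$ with $D(g)\leq B$ is conjugate to an element of $\calB$
or to a product
$$\gamma_1^{m_1}b_1\cdots\gamma_s^{m_s}b_s,$$
where $s\leq s_0$, $m_j\in\bbZ$, $b_j\in\calB$, and the $\gamma_j\in\calB$ are primitive
and extremal.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eps$ and $T$ be given by Lemma \ref{lem:closing} for the gap constant $\eta$, so
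that the element $h$ in that lemma is extremal. Partition $\calS$ into $n$ sets of
diameter less than $\eps$.

(1) By the definition of $\beta$, there is $g$ with $\ell_\sigma(g)>0$ and
$D(g)/\ell(g)<\eps/(nT)$. By \eqref{eq:delta} and averaging, $\delta$ increases by less
than $\eps$ on some interval $[t,t+nT]$. Two of the points $\xi(t+jT)$, $0\leq j\leq n$,
lie in the same member of the partition. Now apply Lemma \ref{lem:closing}.

(2) There are finitely many conjugacy classes with $\ell(g)\leq B/\beta$, and we put
representatives of them in $\calB$. All other $g$ with $D(g)\leq B$ have
$\ell_\sigma(g)>0$, so we may choose $c$ and $w$ as in \eqref{eq:delta}. Label each
integer $t\in[0,\ell(g)]$ by the member of the partition containing $\xi(t)$,
together with the number $\lfloor(\delta(t)-\delta(0))/\eps\rfloor$. There are at most
$s_0:=n(\lfloor B/\eps\rfloor+1)$ labels.

Put $t_1=0$. Given $t_j$, let $t_j'$ be the last integer with the same label as $t_j$,
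and put $t_{j+1}=t_j'+1$. The labels of the $t_j$ are distinct, so we reach
$t_s'=\lfloor\ell(g)\rfloor$ for some $s\leq s_0$. Choose $f_1,\dots,f_s\in\Gamma$ such that
$d(f_jo,c(t_j))$ is at most the diameter of $X$, and put $f_{s+1}=gf_1$. Then
$$f_1^{-1}gf_1=(f_1^{-1}f_2)\cdots(f_s^{-1}f_{s+1}).$$
If $t_j'-t_j<T$, the factor $f_j^{-1}f_{j+1}$ lies in a fixed finite set. Otherwise, by
Lemma \ref{lem:closing}, both $f_jo$ and $f_{j+1}o$ lie at uniformly bounded distance
from one extremal axis. Then $f_j^{-1}f_{j+1}=b\gamma^mb'$, where $b$ and $b'$ lie in a
fixed finite set, and $\gamma$ is one of finitely many representatives of the
primitive extremal classes. Collecting the bounded factors gives the result.
\end{proof}

\subsection{Matching words}\label{sec:matching}
Write $\Delta(x):=\diag(x,x^{-1})$, and index the rows and columns of $2\times2$
matrices by the signs $+$ and $-$. For a tuple of matrices $a=(a_i)_{i\in\bbZ/r}$, set
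\begin{equation}\label{eq:P}
P_a(x):=\tr\big(\Delta(x_1)a_1\cdots\Delta(x_r)a_r\big)
=\sum_{\epsilon\in\{\pm\}^r}\ \prod_{i}(a_i)_{\epsilon_i\epsilon_{i+1}}\,x_i^{\epsilon_i}.
\end{equation}
Call a matrix in $\GL(2,\bbR)$ \emph{full} if none of its entries is zero. The next
lemma says that these polynomials share many values only for the obvious reason.
Its proof is independent of the rest of the paper and is given in Section
\ref{sec:trace}.

\begin{lemma}\label{lem:trace}
Let $a=(a_i)_{i\in\bbZ/r}$ and $c=(c_j)_{j\in\bbZ/s}$ be tuples of full matrices, where
$r\geq4$ and $s\geq1$.
\begin{enumerate}[(1)]
\item Consider an infinite sequence of solutions of $P_a(x)=P_c(y)$ lying in a
finitely generated subgroup of $\bbR_{>0}^{r+s}$. Assume that all coordinates tend to
infinity, and that no nontrivial Laurent monomial in $x$ is constant on a
subsequence. Then $s=r$. Moreover, there are constants $\kappa_j>0$ and a bijection
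$\iota$ of $\bbZ/r$, preserving or reversing the cyclic order, such that
$y_j=\kappa_jx_{\iota(j)}$ on a subsequence, and this substitution makes
$P_a(x)=P_c(y)$ an identity in $x$.
\item If $s=r$ and $P_a=P_c$, then there are diagonal matrices $d_i\in\GL(2,\bbR)$
such that $c_i=d_ia_id_{i+1}^{-1}$ in $G$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{assume}\label{assume}
For the rest of this section, $\Gamma$ and $\Gamma'$ are surface groups, and $\sigma$ has
a gap for both, with the same maximal stretch $\beta$. Using Proposition
\ref{prop:blocks}(1), we fix an extremal element $\gamma\in\Gamma$, with axis $A$. We
choose coordinates in which $\gamma=\Delta(\lambda)$ with $\lambda>1$.
\end{assume}

Distinct axes of a surface group have no common endpoint. Hence every $a\in\Gamma$
with $aA\neq A$ is full. Call a tuple $(a_1,\dots,a_r)$ in $\Gamma$ \emph{admissible} if
$r\geq4$ and $a_iA\neq A$ for all $i$. For such a tuple, set
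\begin{equation}\label{eq:gk}
g_k:=\gamma^{k}a_1\,\gamma^{k^2}a_2\cdots\gamma^{k^r}a_r.
\end{equation}

\begin{prop}\label{prop:match}
Suppose that for infinitely many $k$ we are given $g_k'\in\Gamma'$ with
$\ell(g_k')=\ell(g_k)$. Then there are $z_i\in G$, for $i\in\bbZ/r$, such that each $z_iA$
is an extremal axis of $\Gamma'$, and such that for infinitely many of these $k$:
\begin{enumerate}[(1)]
\item $z_i\,\gamma^{k^i}a_i\,z_{i+1}^{-1}\in\Gamma'$ for $1\leq i\leq r$;
\item $g_k'$ is conjugate in $\Gamma'$ to $z_1g_k^{\pm1}z_1^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $x_i=\lambda^{k^i}$, so that $\tr g_k=P_a(x)$. All coefficients in \eqref{eq:P} are
nonzero, and $|\sigma(\lambda)|=\lambda^{\pm\beta}$ because $\gamma$ is extremal. So one
term of \eqref{eq:P} dominates, both before and after applying $\sigma$, and
$$|\tr g_k|\asymp x_1\cdots x_r,\qquad|\sigma(\tr g_k)|\asymp(x_1\cdots x_r)^\beta.$$
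Hence $\ell(g_k)\to\infty$, while $D(g_k')=D(g_k)$ stays bounded.

By Proposition \ref{prop:blocks}(2), after conjugating in $\Gamma'$ and passing to a
subsequence, we have
$$g_k'=\gamma_1^{m_1}b_1\cdots\gamma_s^{m_s}b_s,$$
where $b_j\in\Gamma'$, the $\gamma_j\in\Gamma'$ are primitive and extremal, and only the
exponents $m_j$ depend on $k$. Among all such expressions, over all subsequences,
choose one with $s$ minimal. We have $s\geq1$, since the lengths are unbounded.

No $m_j$ is constant on a subsequence, as that power could be absorbed in
$b_{j-1}$. So after a further extraction, and inverting some of the $\gamma_j$, all $m_j$
tend to $+\infty$. If $s\geq2$, then $b_j$ does not carry the axis of $\gamma_{j+1}$ to that
of $\gamma_j$. Indeed, we would then have $b_j\gamma_{j+1}b_j^{-1}=\gamma_j^{\pm1}$, and two
powers could be merged.

Write $\gamma_j=p_j\Delta(\mu_j)p_j^{-1}$ with $p_j\in\SL(2,\bbR)$ and $\mu_j>1$. Put
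$y_j=\mu_j^{m_j}$ and $c_j=p_j^{-1}b_jp_{j+1}$, so that $\tr g_k'=\pm P_c(y)$. Passing to a
subsequence and changing the sign of $c_1$ if needed, we have $P_a(x)=P_c(y)$. The
$c_j$ are full, except that $c_1$ may be diagonal when $s=1$. In that case $P_c$ is
unchanged if we replace $c_1$ by a full matrix with the same diagonal. So Lemma
\ref{lem:trace}(1) applies in all cases. It gives $s=r$, and in particular the case
$s=1$ does not occur.

Conjugating $g_k'$ rotates its blocks, and inverting it reverses their order. Neither
operation changes the trace as a function of the variables attached to the blocks.
We may therefore assume that $\iota$ is the identity. Then $y_i=\kappa_ix_i$ on a
subsequence, and the tuples $(a_i)$ and $(\Delta(\kappa_i)c_i)$ have the same
polynomial. By Lemma \ref{lem:trace}(2), we have
$\Delta(\kappa_i)c_i=d_ia_id_{i+1}^{-1}$ in $G$, with $d_i$ diagonal.

Set $z_i:=p_id_i$. Then $z_iA$ is the axis of $\gamma_i$, and
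$$z_i\,\gamma^{k^i}a_i\,z_{i+1}^{-1}
=p_i\,\Delta(x_i)\Delta(\kappa_i)c_i\,p_{i+1}^{-1}=\gamma_i^{m_i}b_i.$$
This proves (1), and multiplying these equations proves (2).
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}(1)}\label{sec:end}
Let $\Gamma$ act on $\Gamma'\bs G$ on the right, and put
$$\calO:=\{\Gamma'z:\ zA\text{ is an extremal axis of }\Gamma'\}.$$
This is a finite union of closed orbits of $\{\Delta(x):x>0\}$. Each of them is a
circle, on which $\gamma$ acts by a rotation. We replace $\gamma$ by a power so that each
of these rotations is trivial or irrational. Then \emph{every $\gamma$-periodic point
of $\calO$ is fixed by $\gamma$}, and this remains true for any further power.

\begin{lemma}\label{lem:test}
There is a finite set $S\subseteq\Gamma$ such that every $\omega\in\Gamma'\bs G$ with
$\omega S\subseteq\calO$ has a finite $\Gamma$-orbit.
\end{lemma}

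\begin{proof}
Fix $a\in\Gamma$ with $aA\neq A$, and let $\calF:=\{\omega\in\calO:\omega a\in\calO\}$. If
$\Gamma'z\in\calF$, then $(zA,zaA)$ is a pair of extremal axes of $\Gamma'$ at distance
$d(A,aA)$. The extremal axes cover finitely many closed geodesics, so such pairs lie
in finitely many $\Gamma'$-orbits. The stabilizer of $(A,aA)$ in $G$ is finite, because
these two geodesics have four distinct endpoints. Hence $\calF$ is finite.

For each $\omega\in\calF$ with infinite orbit, choose $b_\omega\in\Gamma$ with
$\omega b_\omega\notin\calF$. Let $S$ consist of $1$, $a$, and all the elements $b_\omega$ and
$b_\omega a$. If $\omega S\subseteq\calO$, then $\omega\in\calF$. If its orbit were infinite,
we would also get $\omega b_\omega\in\calF$, a contradiction.
\end{proof}

We say that an admissible tuple \emph{visits} $S$ if every element of $S$ occurs among
the partial products $1,a_1,a_1a_2,\dots,a_1\cdots a_r$. Such tuples exist, with any
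prescribed total product. Indeed, if $hA=A$ and $aA\neq A$, then $h=(ha)a^{-1}$ is a
product of two elements that move $A$.

\begin{prop}\label{prop:detect}
Let $(a_1,\dots,a_r)$ be admissible and visit $S$, and define $g_k$ by \eqref{eq:gk}.
For all large $k$, every $g'\in\Gamma'$ with $\ell(g')=\ell(g_k)$ has the form
$zg_k^{\pm1}z^{-1}$, where $z\in G$ and $z\Gamma z^{-1}$ is commensurable with $\Gamma'$.
\end{prop}

\begin{proof}
Suppose there are counterexamples $g_k'$ for infinitely many $k$. Apply Proposition
\ref{prop:match} to them, and put $\omega_i:=\Gamma'z_i\in\calO$. The equation
$\omega_i\gamma^{k^i}a_i=\omega_{i+1}$ holds for at least two values of $k$. So $\omega_i$ is
$\gamma$-periodic, hence fixed by $\gamma$, and $\omega_ia_i=\omega_{i+1}$. It follows that
$\omega_1S\subseteq\calO$.

By Lemma \ref{lem:test}, the stabilizer $\Gamma\cap z_1^{-1}\Gamma'z_1$ of $\omega_1$ has
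finite index in $\Gamma$. It is then a lattice, so it also has finite index in
$z_1^{-1}\Gamma'z_1$. By Proposition \ref{prop:match}(2), some $g_k'$ has the required
form with $z\in\Gamma'z_1$. This is a contradiction.
\end{proof}

We can now state the general criterion.

\begin{thm}\label{thm:gap}
Let $X=\Gamma\bs\bbH^2$ be a surface such that some conjugate $\sigma$ has a gap for
$\Gamma$. Let $Y=\Gamma'\bs\bbH^2$ be any surface.
\begin{enumerate}[(1)]
\item If $\sigma$ is expanding and $\calL(X)=\calL(Y)$, then $X$ and $Y$ are
commensurable.
\item If $X$ and $Y$ are isospectral, then they are commensurable and form a Sunada
pair.
\end{enumerate}
\end{thm}

By Lemma \ref{lem:expanding} and Proposition \ref{prop:polygon}, this implies Theorem
\ref{thm:main}.

\begin{proof}[Proof of commensurability]
In both cases, Lemma \ref{lem:transfer} shows that Standing assumptions \ref{assume}
hold. Take $g_k$ as in Proposition \ref{prop:detect}, with $k$ large. Since
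$\ell(g_k)\in\calL(Y)$, the proposition provides $z\in G$ such that $z\Gamma z^{-1}$ is
commensurable with $\Gamma'$.
\end{proof}

\section{Sunada pairs}\label{sec:sunada}

In this section we finish the proof of Theorem \ref{thm:gap}(2). So $X$ and $Y$ are
isospectral, $\sigma$ has a gap for both groups, and after conjugating $\Gamma'$ we may
assume that $\Gamma$ and $\Gamma'$ are commensurable.

\begin{claim}
$\Gamma$ is not arithmetic.
\end{claim}

\begin{proof}
If it were, the numbers $(\tr g)^2$ would be algebraic integers generating a number
field, and they would be bounded under every complex embedding of that field other
than the inclusion \cite{takeuchi}. So either $\ell_\sigma=0$ or $\ell_\sigma=\ell$. In
neither case is there a gap.
\end{proof}

By Margulis' theorem, a non-arithmetic lattice in $G$ has finite index in its
commensurator \cite[Chapter IX]{margulis}. So the commensurator $C\subseteq G$ of
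$\Gamma$ is a lattice containing $\Gamma$ and $\Gamma'$. Let $N\subseteq\Gamma\cap\Gamma'$ be a
normal subgroup of finite index in $C$. The finite group $\Phi:=C/N$ acts on the
surface $Z:=N\bs\bbH^2$, and $X$ and $Y$ are the quotients of $Z$ by $\Gamma/N$ and
$\Gamma'/N$.

For $\Theta\in\{\Gamma,\Gamma'\}$, let $\chi_\Theta(f)$ be the number of fixed points of
$f\in C$ on $C/\Theta$. This is a class function on $\Phi$. The two subgroups meet every
conjugacy class of $\Phi$ equally often exactly when $\chi_\Gamma=\chi_{\Gamma'}$. Both
functions vanish on elements that are conjugate into neither group. By symmetry, it
is therefore enough to prove:

\begin{claim}
$\chi_\Gamma(f)=\chi_{\Gamma'}(f)$ for every $f\in\Gamma$.
\end{claim}

\begin{proof}
We use Subsection \ref{sec:end} for the two pairs $(\Gamma,\Gamma')$ and $(\Gamma,\Gamma)$.
Replace $\gamma$ by a power that is suitable for both pairs and lies in $N$. Choose an
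admissible tuple with product $f$ that visits both of the sets given by Lemma
\ref{lem:test}. Let $g:=g_k$ with $k$ large. Then $g\in fN$. By Proposition
\ref{prop:detect}, every element of $\Gamma$ or $\Gamma'$ of length $\ell(g)$ is conjugate
in $C$ to $g^{\pm1}$.

For $1\neq h\in\Theta$, let $h_0$ be its primitive root in $\Theta$. Set
$$m(\Theta):=\sum_{[h]}\ell(h_0),$$
where the sum is over the conjugacy classes of $\Theta$ with $\ell(h)=\ell(g)$. This
number is determined by the primitive lengths and their multiplicities, so
$m(\Gamma)=m(\Gamma')$.

The centralizer $Z_C(g)$ acts on the axis of $g$ by translations. Let $\tau$ be the
least positive translation length, and let $e$ be the order of the kernel of this
action. The conjugacy classes of $\Theta$ contained in the $C$-class of $g$ correspond
to the $Z_C(g)$-orbits of fixed points of $g$ in $C/\Theta$. The orbit corresponding to
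$h$ has size $[Z_C(h):\langle h_0\rangle]=e\,\ell(h_0)/\tau$. So these classes contribute
$(\tau/e)\chi_\Theta(g)$ to $m(\Theta)$. The same holds for $g^{-1}$, which has the same
fixed points. Hence
$$m(\Theta)=\nu\,\frac{\tau}{e}\,\chi_\Theta(g),$$
where $\nu=1$ if $g$ is conjugate to $g^{-1}$ in $C$, and $\nu=2$ otherwise. The factor
$\nu\tau/e$ does not depend on $\Theta$. Since $g\in fN$, the claim follows.
\end{proof}

\section{Trace polynomials}\label{sec:trace}

In this section we prove Lemma \ref{lem:trace}. The arithmetic input is the
following theorem.

\begin{thm}[{Laurent \cite{laurent}}]\label{thm:laurent}
Let $V\subseteq(\bbC^\times)^n$ be a closed subvariety. The points of $V$ that belong to a
given finitely generated subgroup lie in finitely many cosets of subtori, each of
which is contained in $V$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:trace}(1)]
By Theorem \ref{thm:laurent}, we may pass to a subsequence that lies in one coset of
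a subtorus $T$, on which $P_a(x)=P_c(y)$ holds identically. Let $e_i$ and $v_j$ be the
characters of $T$ given by the coordinates $x_i$ and $y_j$, written additively. A
monomial that is trivial on $T$ is constant on our sequence. So the $e_i$ are linearly
independent and the $v_j$ are nonzero.

We compare Newton polytopes on this coset. That of $P_a$ is the parallelepiped
$\sum_i[-e_i,e_i]$. That of $P_c$ is the zonotope $\sum_j[-v_j,v_j]$, because each vertex
of the zonotope comes from exactly one term of \eqref{eq:P}, and that term has a
nonzero coefficient. Every $v_j$ is parallel to an edge of the zonotope. Therefore
$v_j=\theta_je_{\iota(j)}$ for some $\iota(j)\in\bbZ/r$ and some rational $\theta_j$.

On our sequence we then have $y_j=\kappa_jx_{\iota(j)}^{\theta_j}$ with constants
$\kappa_j>0$. All coordinates tend to infinity, so $\theta_j>0$. Comparing the lengths of
edges gives
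\begin{equation}\label{eq:sum}
\sum_{\iota(j)=i}\theta_j=1\qquad\text{for every }i.
\end{equation}
Let $q$ be a common denominator of the $\theta_j$. The coordinates generate the
character group of $T$, so $\dim T=r$, and the coset is parametrized by
$$x_i=u_i^{q},\qquad y_j=\kappa_j\,u_{\iota(j)}^{q\theta_j}.$$
With this substitution, $P_a(x)=P_c(y)$ is an identity of Laurent polynomials in
$u_1,\dots,u_r$.

Call $\iota(j)$ the \emph{color} of $j$. By \eqref{eq:sum} every color occurs. Also, a
term of $P_c$ has degree $\pm q$ in $u_i$ exactly when $\epsilon_j=\pm$ for all $j$ of
color $i$. By an \emph{arc} we mean a nonempty proper subset of $\bbZ/s$ consisting of
consecutive indices.

\begin{claim}\label{claim:arc}
For every $i$, the set $I_i:=\iota^{-1}\{i,i+1\}$ is an arc.
\end{claim}

\begin{proof}
On both sides of the identity, take the coefficient of $\prod_{l\neq i,i+1}u_l^q$. This is
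a Laurent polynomial in $u:=u_i$ and $u':=u_{i+1}$. For $P_a$ it equals, up to a unit,
$$(\alpha_{++}u'^{\,2q}+\alpha_{+-})\,u^{2q}+(\alpha_{-+}u'^{\,2q}+\alpha_{--}),$$
where $\alpha_{\epsilon\epsilon'}=(a_{i-1})_{+\epsilon}(a_i)_{\epsilon\epsilon'}(a_{i+1})_{\epsilon'+}$.
The matrix $\alpha$ is invertible and has nonzero entries. So the two polynomials in
parentheses are coprime and have simple roots. By Eisenstein's criterion, the
displayed polynomial is irreducible.

For $P_c$, we have set $\epsilon_j=+$ for all $j\notin I_i$. The sum \eqref{eq:P} then splits
as a nonzero constant times a product, with one factor for each maximal arc
$\{j,\dots,j'\}$ in $I_i$. This factor is the $(+,+)$ entry of
$$c_{j-1}\Delta(y_j)c_j\cdots\Delta(y_{j'})c_{j'}.$$
It is not a unit: the terms with all signs $+$ and with all signs $-$ are its unique
terms of highest and lowest total degree, and both are nonzero. By irreducibility,
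there is only one maximal arc.
\end{proof}

Since $r\geq4$, the arcs $I_{i-1}$ and $I_i$ both miss the color $i+2$. Their
intersection $\iota^{-1}(i)$ is therefore an arc. By Claim \ref{claim:arc}, the arcs of
colors $i$ and $i+1$ are adjacent. So the colors appear around $\bbZ/s$ in their cyclic
order or in its reverse. It remains to prove:

\begin{claim}
Each color occurs only once.
\end{claim}

\begin{proof}
Suppose that the arc $\iota^{-1}(i)=\{j,\dots,j'\}$ has at least two elements. Write
$P_c=\tr(MM')$, where
$$M=\Delta(y_j)c_j\cdots c_{j'-1}\Delta(y_{j'}),\qquad
M'=c_{j'}\Delta(y_{j'+1})\cdots\Delta(y_{j-1})c_{j-1}.$$
Here $M$ depends only on $u_i$, and $M'$ depends only on the other variables. Choose a
sign for each color $l\neq i$, and consider the corresponding monomial
$\prod_{l\neq i}u_l^{\pm q}$. Its coefficient in $M'$ is a nonzero multiple of
$c_{j'}E_{\epsilon\epsilon'}c_{j-1}$. Here $E_{\epsilon\epsilon'}$ is a matrix unit, and $\epsilon$ and
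$\epsilon'$ are the signs chosen for the colors of $j'+1$ and $j-1$. These two colors are
different, so all four matrix units occur. Hence the coefficients of $M'$ span
$M_2(\bbR)$.

In $P_a$, the variable $u_i$ occurs only with the exponents $\pm q$. The same must then be
true of every entry of $M$. But the $(+,-)$ entry of $M$ has a nonzero leading term of
degree $q(1-2\theta_{j'})$. Since $0<\theta_{j'}<1$, this is a contradiction.
\end{proof}

Thus $\iota$ is a bijection preserving or reversing the cyclic order, and all $\theta_j$
equal $1$ by \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trace}(2)]
Put $R_i(\epsilon,\epsilon'):=(c_i)_{\epsilon\epsilon'}/(a_i)_{\epsilon\epsilon'}$. Comparing coefficients in
\eqref{eq:P} gives $\prod_iR_i(\epsilon_i,\epsilon_{i+1})=1$ for all choices of signs. Let one
sign vary, or two consecutive signs, and set the others equal to $+$. We find that
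$$R_{i-1}(+,\epsilon)\,R_i(\epsilon,+)\qquad\text{and}\qquad
R_{i-1}(+,\epsilon)\,R_i(\epsilon,\epsilon')\,R_{i+1}(\epsilon',+)$$
do not depend on $\epsilon$ and $\epsilon'$. So $R_i(\epsilon,\epsilon')$ is a constant multiple of
$R_i(\epsilon,+)/R_{i+1}(\epsilon',+)$. We can take $d_i:=\diag(R_i(+,+),R_i(-,+))$.
\end{proof}

\section{The non-polygonal case}\label{sec:stretch}

Finally, we give a geometric condition under which Theorem \ref{thm:gap} applies to a
surface without mirrors. Let $\sigma:F\to\bbC$ be an expanding conjugate. Then
$\sigma(\Gamma)$ acts on $\bbH^3$ with translation lengths $\ell_\sigma$, and it fixes no
point at infinity. We use the following result.

\begin{thm}[{Gu\'eritaud--Kassel \cite[Theorem 1.3 and Corollary 1.12]{gk}}]
In this situation there is a $\sigma$-equivariant $\beta$-Lipschitz map
$f:\bbH^2\to\bbH^3$. Let $E_\sigma$ be the set of points at which every such map has local
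Lipschitz constant $\beta$. Then $E_\sigma$ is a $\Gamma$-invariant geodesic lamination,
and $f$ can be chosen to have local Lipschitz constant less than $\beta$ off $E_\sigma$.
\end{thm}

\begin{thm}\label{thm:stretch}
Let $X$ be a surface with an expanding complex conjugate $\sigma$ such that $E_\sigma$
projects to a finite union of closed geodesics. Then both conclusions of Theorem
\ref{thm:main} hold for $X$.
\end{thm}

\begin{proof}
Choose $f$ as in the last sentence of the previous theorem. Let $x$ lie on the axis of
$g\in\Gamma$, and let $y\in[x,gx]$. Then
$$\ell_\sigma(g)\leq d(f(x),f(gx))\leq d(f(x),f(y))+\beta\big(\ell(g)-d(x,y)\big),$$
so that $\beta d(x,y)-d(f(x),f(y))\leq D(g)$. Hence $f$ multiplies distances by exactly
$\beta$ along any geodesic $c$ as in Lemma \ref{lem:criterion}, and so $c\subseteq E_\sigma$.
By that lemma $\sigma$ has a gap, and Theorem \ref{thm:gap} applies.
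\end{proof}

\begin{rem}
Thurston showed that for typical pairs of Fuchsian representations the maximally
stretched lamination is a simple closed geodesic \cite{thurston}. We do not know
whether every non-arithmetic surface group has a conjugate with a gap. By Theorem
\ref{thm:gap} and Reid's theorem, this would give a positive answer to Question
\ref{q:reid} for all closed surfaces.
\end{rem}

\end{document}
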